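# Pure Nash Equilibria on Unrelated Machines in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an atomic resource selection game, each player puts an indivisible weight on one of her allowed resources and pays a nondecreasing function of its load. Pure Nash equilibria always exist. For more than twenty years it has been unknown whether they can be found efficiently, even for linear costs. We give a polynomial-time reduction to mean-payoff games for all affine costs and arbitrary resource-dependent weights. By the recent polynomial-time algorithms for mean-payoff games, an exact equilibrium on unrelated machines can therefore be computed in polynomial time, from any schedule and without increasing its makespan. For arbitrary nondecreasing costs, and even for matroid strategy spaces, we give a fully polynomial approximation scheme and a pseudo-polynomial exact algorithm. These two algorithms are elementary and do not use mean-payoff games. Finally, additivity of the loads is essential: with pairwise interference between players, finding an α-approximate equilibrium is PLS-complete for every α.

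## 1. Introduction

### The problem

There are $n$ players and $m$ resources. Player $i$ has a nonempty set $A_i$ of allowed resources and a weight $w_{ij}\ge0$ for each $j\in A_i$. A profile $\sigma$ chooses $\sigma(i)\in A_i$ for each player. Resource $j$ then has load $L_j=\sum_{i:\sigma(i)=j}w_{ij}$, and each of its users pays $f_j(L_j)$, where $f_j$ is nonnegative and nondecreasing. For $\alpha\ge1$, the profile is an *α-approximate equilibrium* if

$$f_{\sigma(i)}(L_{\sigma(i)})\le\alpha\, f_k(L_k+w_{ik})\qquad\text{for all } i \text{ and all } k\in A_i\setminus\{\sigma(i)\}.$$

For $\alpha=1$ it is a *pure Nash equilibrium*. The *makespan* is $\max_j f_j(L_j)$.

The case $f_j(L)=L$ is selfish load balancing on *unrelated machines*. The case $w_{ij}=w_i$ with linear $f_j$ is that of *restricted related machines*. In the *matroid* version of the game, player $i$ chooses a base of a matroid on $A_i$, adds $w_{ij}$ to each resource $j$ in that base, and pays the sum of their costs.

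Gonczarowski and Tennenholtz [GT] solved the nonatomic version of these games, including resource-dependent ("I.D.-dependent") weights, by lowering pistons onto a system of liquids. They asked how strong such hydraulic calculation is, and whether it reaches beyond linear programming. We take up the indivisible case, where existence is easy and computation is the main question.

### Previous results

Equilibria exist by a lexicographic potential argument [FKKMS, EKM], which extends to weighted matroid games [ARV09]. Polynomial-time algorithms were known for:

- unweighted players, with singleton [IMNSS] or matroid [ARV08] strategies;
- weights $w_{ij}=w_i$ when every player may use every resource [FKKMS, FGLMR];
- weights $w_{ij}=w_i$ and arbitrary allowed sets when the machines are identical, by Gairing, Lücking, Mavronicolas and Monien [GLMM].

Fotakis et al. [FKLMPS] list the last two as the only weighted congestion games known to be efficiently solvable. They also prove PLS-completeness for linear weighted games on series-parallel networks. For unrelated machines, the general convergence bounds of [EKM] are exponential.

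For approximate equilibria with weights $w_{ij}=w_i$, the algorithms of Caragiannis, Fanelli, Gravin and Skopalik [CFGS] give the factor $(3+\sqrt5)/2+\varepsilon$ for linear costs and $d^{O(d)}$ for polynomials of degree $d$. In general congestion games with arbitrary costs, every factor is PLS-hard [SV]. To our knowledge, neither an approximation scheme nor a pseudo-polynomial algorithm was known for equilibria on unrelated machines.

### New results

All numbers are written in binary unless stated otherwise.

**Theorem 1.** *Let $f_j(L)=c_jL+b_j$, where all $c_j,b_j,w_{ij}$ are nonnegative rationals. Given any profile, a pure Nash equilibrium of no larger makespan can be computed in deterministic polynomial time with an oracle for mean-payoff games. By Theorem M below, it can therefore be computed in deterministic polynomial time.*

Thus every approximation algorithm for the makespan can be made to output an equilibrium. With [LST], for example, we obtain in polynomial time an exact equilibrium on unrelated machines whose makespan is at most twice the optimum over all schedules.

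**Theorem 2.** *Consider the matroid version, with independence oracles, integer weights $w_{ij}$, and arbitrary nondecreasing rational-valued costs computable in polynomial time.*

*(a) A $(1+\varepsilon)$-approximate equilibrium can be computed in time polynomial in the input size and $1/\varepsilon$.*

*(b) Given a list containing all attainable resource costs, an exact equilibrium can be computed in time polynomial in the sizes of the input and the list.*

Part (b) gives polynomial time for unary weights, for explicitly listed step functions, and whenever each resource has a bounded number of distinct weights.

**Theorem 3.** *Suppose each player chooses one resource, and resource $j$ with user set $S$ costs $\sum_{Q\subseteq S,\,1\le|Q|\le2}a_{jQ}$, for given integers $a_{jQ}\ge0$. For every $\alpha\ge1$, finding an α-approximate equilibrium is PLS-complete.*

### The external ingredient

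A *mean-payoff game* is a finite directed graph with integer edge weights, in which every vertex has an outgoing edge and belongs to Max or to Min. The owner of the current vertex chooses the next edge. Max maximizes the limit inferior of the average edge weight, and Min minimizes it. Both players have positional strategies that are optimal from every vertex [EM].

**Theorem M** ([MPG]; see also [LXF]). *The values of all vertices of a mean-payoff game can be computed in deterministic polynomial time.*

This is a 2026 result, available in preprint form. The paper [MPG] credits the first such algorithm to OpenAI. We use it as a black box, and only for the last sentence of Theorem 1.

### The idea

In the nonatomic game, the highest containers can be settled first and then forgotten. With indivisible jobs this fails. A job on a high machine may be content only because a low machine is slightly too full for it, and later moves among the low machines can open that space.

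We therefore pair the descending pistons, a *ceiling* on loads, with a rising *floor*. The floor is a system of prices that certifies lower bounds on the final loads. A job is frozen when the floor guarantees that each of its alternatives will cost at least the ceiling, and it never has to be reconsidered.

## 2. The exact algorithm

Put $p_{ij}=c_jw_{ij}$ and clear denominators, so that all $p_{ij}$ and $b_j$ are nonnegative integers. We speak of jobs $1,\dots,n$ and machines $1,\dots,m$. The cost, or *height*, of machine $j$ is

$$h_j(\sigma)=b_j+\sum_{i:\sigma(i)=j}p_{ij}.$$

Let $E=\{(i,j):j\in A_i\}$. We write $[P]$ for $1$ if $P$ holds and $0$ otherwise.

### Prices and floors

A *state* consists of a profile $\sigma$, an integer ceiling $T$, and a set $F$ of *free* jobs. The other jobs are *frozen*. Put

$$B_j=b_j+\sum_{i\notin F,\ \sigma(i)=j}p_{ij}.$$

For a price array $t\in\mathbb Z^E$, let

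$$u_i(t)=\min_{j\in A_i}\,(t_{ij}+p_{ij}).$$

A free job with $u_i(t)<T$ *demands* the lowest-numbered machine attaining this minimum. All other jobs demand nothing. Equivalently, a free job $i$ demands $j$ if and only if $t_{ij}\le\beta_{ij}(t)$, where

$$\beta_{ij}(t)=\min\Big(\{T-1\}\cup\{t_{ik}+p_{ik}-[k<j]:k\in A_i,\ k\ne j\}\Big)-p_{ij}.$$

The function $\beta_{ij}$ is nondecreasing in $t$ and does not depend on any price at machine $j$. Put

$$H_j(t)=B_j+\sum_{i\text{ demands }j}p_{ij}.$$

**Definition.** The array $t$ is a *floor* for the state if, for every $(i,j)\in E$, including those with $i$ frozen,

$$t_{ij}\ \le\ B_j+\sum_{a\in F:\ j\in A_a}p_{aj}\cdot\big[\,t_{ij}-[a<i]\le\beta_{aj}(t)\,\big].\tag{1}$$

It is *flat* if $t_{ij}-[a<i]\le t_{aj}$ for all $(i,j),(a,j)\in E$.

Roughly, (1) says that each price is covered by the frozen load together with the free jobs willing to accept that price. The terms $[a<i]$ and $[k<j]$ break ties.

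Raising one coordinate of a floor can violate only that coordinate's own constraint. The coordinatewise maximum of two floors is a floor, by monotonicity of $\beta$. The zero array is a floor, and floors are bounded above. Hence every state has a *greatest floor*. Section 3 shows how to compute it.

**Lemma 4.**

*(a) Every floor satisfies $t_{ij}\le H_j(t)$ for all $(i,j)\in E$.*

*(b) Every flat array satisfying these inequalities is a floor.*

*(c) The greatest floor is flat.*

*(d) At the greatest floor, if some job demands $j$, then $H_j(t)\le u_i(t)$ for some job $i$ demanding $j$.*

*Proof.* (a) Fix $j$, and let $i$ be the smallest index maximizing $t_{ij}$. Every job $a$ counted in constraint $(i,j)$ satisfies

$$t_{aj}\le t_{ij}-[a<i]\le\beta_{aj}(t),$$

so it demands $j$. Thus the largest price at $j$ is at most $H_j(t)$.

(b) If $a$ demands $j$, then $t_{ij}-[a<i]\le t_{aj}\le\beta_{aj}(t)$. So the right side of (1) is at least $H_j(t)$.

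(c) Suppose $t_{aj}<s$, where $s=t_{ij}-[a<i]$. Raise $t_{aj}$ to $s$. For every job $e$ we have $[e<i]\le[e<a]+[a<i]$, and hence

$$s-[e<a]\le t_{ij}-[e<i].$$

Every job counted in constraint $(i,j)$ is therefore counted in the new constraint $(a,j)$. Since $s\le t_{ij}$, that constraint holds. This contradicts maximality.

(d) Among the jobs demanding $j$, let $i$ be the largest index minimizing $t_{ij}$. Every other job $a$ demanding $j$ satisfies

$$t_{ij}+1-[a<i]\le t_{aj}\le\beta_{aj}(t).$$

So after raising $t_{ij}$ by one, the right side of its constraint is at least $H_j(t)-p_{ij}$. By maximality the raised constraint fails. Therefore $H_j(t)-p_{ij}\le t_{ij}$, that is, $H_j(t)\le u_i(t)$. ∎

### The algorithm

Start from the given profile, with every job free and $T$ equal to the makespan. While $F\ne\emptyset$, perform the following round.

1. Compute the greatest floor $t$.
2. If $u_i(t)<T$ for **every** free job, move each free job to the machine it demands, and then set $T:=\max_{i\in F}u_i(t)$. Otherwise leave $\sigma$ and $T$ unchanged.
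3. Freeze every free job with $u_i(t)\ge T$ on its current machine, and record $T_i:=T$ for it.

Each round freezes a job, so there are at most $n$ rounds. The ceiling never increases.

**Lemma 5 (ceilings hold).** *Throughout the algorithm, $h_{\sigma(i)}(\sigma)\le T$ for every free job $i$, and $h_{\sigma(i)}(\sigma)\le T_i$ for every frozen job $i$. The makespan never exceeds its initial value.*

*Proof.* The claims hold initially, and Step 3 preserves them. Suppose Step 2 reassigns the free jobs. The new height of machine $j$ is $H_j(t)$, evaluated in the state at the start of the round.

If some job demanded $j$, Lemma 4(d) bounds this height by the new ceiling. The new ceiling is at most every recorded $T_i$ and at most the initial makespan. If no job demanded $j$, the machine now holds only frozen jobs, and its height $B_j$ is at most its previous height. ∎

**Lemma 6 (floors persist).** *The array $t$ computed in a round is a floor for the state at the end of that round.*

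*Proof.* By Lemma 4(a,c), $t$ is flat and satisfies $t_{ij}\le H_j(t)$ at the start of the round. By Lemma 4(b), it suffices to show that the change of state does not decrease $H_j(t)$.

Previously frozen jobs do not move. Consider a job $i$ that demanded $j$. If it remains free, then $u_i(t)$ is below the new ceiling, so it still demands $j$. If it becomes frozen, the ceiling must have been lowered, since $u_i(t)$ was below the old ceiling. In that case Step 2 placed it on $j$, and it now contributes to $B_j$. ∎

**Correctness.** By Lemma 6, the greatest floors of successive rounds are coordinatewise nondecreasing, and the last one is a floor for the final state. In that state $F=\emptyset$, so (1) reads $t_{ij}\le h_j(\sigma^*)$, where $\sigma^*$ is the output. Hence this inequality holds for the floor of every round.

Fix a job $i$, and let $t$ be the floor of the round that froze it. For every $k\in A_i$,

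$$h_k(\sigma^*)+p_{ik}\ \ge\ t_{ik}+p_{ik}\ \ge\ u_i(t)\ \ge\ T_i\ \ge\ h_{\sigma^*(i)}(\sigma^*),$$

where the last step is Lemma 5. So $\sigma^*$ is a pure Nash equilibrium, and its makespan is at most the initial one.

## 3. Computing the greatest floor

Call a *threshold system* a family of constraints on $x\in\mathbb Z^V$ of the form

$$x_v\le G_v(x),\qquad G_v(x)=d_v+\sum_r\omega_{vr}\,[\,x_v\le g_{vr}(x)\,]\qquad(v\in V).\tag{2}$$

Here $d_v$ and $\omega_{vr}$ are nonnegative integers. Each $g_{vr}$ is the minimum of a nonempty list of *terms*, and a term is an integer constant $c$ or an expression $x_u+c$ with $u\ne v$. The floor constraints (1) form a threshold system of polynomial size. The following proposition therefore completes the proof of Theorem 1.

**Proposition 7.** *The greatest solution of a threshold system can be computed in polynomial time with an oracle for mean-payoff games.*

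We use two known facts, and include their short proofs. The first is due to Beimel and Weinreb [BW].

**Lemma 8.** *Given integers $\omega_1,\dots,\omega_N\ge0$ and $\theta$, one can construct in polynomial time a circuit of AND gates, OR gates and constants that tests $\sum_r\omega_rz_r\ge\theta$ on Boolean inputs $z_r$.*

*Proof.* Assume $\theta>0$, since otherwise the function is constant. Choose $\ell$ with $2^\ell>\max(\theta,\omega_1,\dots,\omega_N)$, and add the summand $\omega_0=2^\ell-\theta$ with $z_0=1$. Define the carries

$$\gamma_0=0,\qquad \gamma_{k+1}=\Big\lfloor\tfrac12\Big(\gamma_k+\sum_{r=0}^N\operatorname{bit}_k(\omega_r)\,z_r\Big)\Big\rfloor.$$

By induction, $\gamma_k=\lfloor2^{-k}\sum_r(\omega_r\bmod2^k)z_r\rfloor\le N+1$. The desired test is $\gamma_\ell\ge1$.

Represent each carry by the bits $[\gamma_k\ge s]$ for $1\le s\le N+1$. Then $\gamma_{k+1}\ge s$ holds exactly when there are at least $2s$ ones among these bits and the $z_r$ with $\operatorname{bit}_k(\omega_r)=1$. Such unweighted tests have monotone circuits of size $O(N^2)$: if $P_{a,s}$ means that at least $s$ of $y_1,\dots,y_a$ are true, then $P_{a,s}=P_{a-1,s}\vee(y_a\wedge P_{a-1,s-1})$. ∎

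The second fact is the standard link between min/max inequalities and mean-payoff games [MSS, AGG].

**Lemma 9.** *Consider a mean-payoff game with edge weights $c_{vu}$. Impose $z_v\le\max_{v\to u}(z_u+c_{vu})$ at each Max vertex and $z_v\le\min_{v\to u}(z_u+c_{vu})$ at each Min vertex. This system has an integer solution if and only if every vertex has nonnegative value.*

*Proof.* Given a solution, let Max always take a maximizing edge. Every traversed edge has $c_{vu}\ge z_v-z_u$, so the partial sums of the weights are bounded below. Thus all values are nonnegative.

Conversely, keep all of Min's edges and the edges of an optimal positional strategy for Max. This graph has no negative cycle. Let $z_v$ be the least weight of a finite, possibly empty, walk from $v$ in it. Then $z_v\le c_{vu}+z_u$ for every retained edge. ∎

*Proof of Proposition 7.* The sum $G_v$ may take exponentially many values. We use scaling to reduce to two thresholds per variable at a time.

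**Scaling.** Write $\langle y\rangle_q=2^q\lfloor y/2^q\rfloor$. Let $\mathcal S_q$ be the system

$$\langle x_v\rangle_q\le G_v(x)\qquad(v\in V).$$

Its solutions include $0$ and are bounded above. They are closed under coordinatewise maximum, because $G_v$ is nondecreasing in every coordinate other than $v$. Let $x^q$ be the greatest solution. We want $x^0$.

Let $K\ge0$ be the least integer with $2^K>\max_v(d_v+\sum_r\omega_{vr})$. Since $0\le G_v<2^K$, we have $x^K=(2^K-1)\mathbf 1$. We claim that

$$x^{q+1}-2^q\mathbf 1\ \le\ x^q\ \le\ x^{q+1}.\tag{3}$$

The second inequality holds because every solution of $\mathcal S_q$ solves $\mathcal S_{q+1}$. For the first, note that subtracting the same nonnegative number from all coordinates cannot falsify a condition $x_v\le g_{vr}(x)$. Hence, for $x=x^{q+1}$,

$$\langle x_v-2^q\rangle_q=\langle x_v\rangle_q-2^q\le\langle x_v\rangle_{q+1}\le G_v(x)\le G_v(x-2^q\mathbf 1).$$

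So $x^{q+1}-2^q\mathbf 1$ solves $\mathcal S_q$, which proves (3).

Now suppose $x^{q+1}$ is known. By (3), $\langle x^q_v\rangle_q$ lies in the known set

$$\Theta_v=\{\langle x^{q+1}_v\rangle_q-2^q,\ \langle x^{q+1}_v\rangle_q\}.$$

Consider the conditions

$$\bigvee_{\theta\in\Theta_v}\Big(x_v\le\theta+2^q-1\ \ \wedge\ \ G_v(x)\ge\theta\Big)\qquad(v\in V).\tag{4}$$

The vector $x^q$ satisfies them. Every solution of (4) solves $\mathcal S_q$, since $\langle x_v\rangle_q\le\theta\le G_v(x)$. Therefore $x^q$ is the greatest solution of (4).

**From circuits to min/max inequalities.** By Lemma 8, the condition for $v$ in (4) is computed by a polynomial-size monotone circuit whose inputs all have the form $[x_v\le\text{term}]$. This circuit is not constant: it is true at $x^q$ and false when all its inputs are false. So Boolean constants can be eliminated from it.

Replace each input by its term, each AND by $\min$, and each OR by $\max$. Call the resulting function $C_v(x)$. The map $y\mapsto[x_v\le y]$ turns $\min$ into AND and $\max$ into OR. Thus the condition for $v$ is exactly $x_v\le C_v(x)$.

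Introduce a variable for each node of each circuit, and one more variable $z_0$. Impose:

- $y\le x_u+c$ or $y\le z_0+c$ for an input $y$ whose term is $x_u+c$ or $c$, respectively;
- $y\le\min(y',y'')$ or $y\le\max(y',y'')$ for a gate $y$ of that type with inputs $y',y''$;
- $x_v\le y$ for the output $y$ of $C_v$.

With $z_0=0$, a vector $x$ extends to a solution if and only if it satisfies (4). Indeed, each node variable is at most the true value of its node, and the true values are permitted.

To test whether $x^q_v\ge s$, add the constraint $z_0\le x_v-s$. The resulting system is invariant under a common translation of all variables, so we may normalize $z_0=0$. Hence it is solvable exactly when $x^q_v\ge s$. Every variable is on the left of exactly one constraint, so Lemma 9 decides solvability with one mean-payoff game of polynomial size.

Binary search within (3) finds each coordinate of $x^q$. Doing this for $q=K-1,\dots,0$ takes $O(|V|K^2)$ oracle calls. ∎

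This proves Theorem 1.

**Remark.** The output remains an equilibrium if one common nondecreasing function is applied to all costs. Theorem 1 therefore also covers, for example, queueing delays $1/(\mu_j-L_j)$ with rational capacities $\mu_j$, taken to be infinite at or above capacity.

## 4. Arbitrary costs and matroid strategies

For general costs we raise the floor one step at a time, by an ascending auction under a descending ceiling. The auction is a form of deferred acceptance, in the tradition of Kelso and Crawford [KC] and of stable matching with job sizes [DGI].

Let $W_j=\sum_{i:j\in A_i}w_{ij}$. We use three standard matroid facts:

- the augmentation property;
- a base has minimum weight if and only if no single exchange lowers its weight;
- for bases $S,S'$ there is a bijection $\pi:S\setminus S'\to S'\setminus S$ such that every $S-j+\pi(j)$ is a base [Bru].

**Proposition 10.** *Let $r_j:\{0,\dots,W_j\}\to\{0,\dots,R\}$ be nondecreasing functions, given by oracles. In time polynomial in $R$ and the input size, one can find bases $S_1,\dots,S_n$ such that*

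$$r_j(L_j)\le r_k(L_k+w_{ik})\tag{5}$$

*whenever $j\in S_i$, $k\notin S_i$, and $S_i-j+k$ is a base.*

*Proof.* Let $\kappa_j(\tau)$ be the largest $L\in\{0,\dots,W_j\}$ with $r_j(L)\le\tau$, or $-1$ if there is none. It can be found by binary search.

Maintain bases $S_i$, initially arbitrary, and integer *tolerances* $\tau_{ij}$, initially $0$. If $j\in S_i$, call $i$ a *user* of $j$, with *bid* $\kappa_j(\tau_{ij})-w_{ij}$.

Run phases $T=R,R-1,\dots,1$. In phase $T$, a user $i$ of $j$ is *frozen* there if $\tau_{ij}\ge T$, and *active* otherwise. At the start of the phase, record $S_i^0:=S_i$ for every player. Then, as long as some resource $j$ has an active user $i$ whose bid is lowest among its active users and for whom $L_j>\kappa_j(\tau_{ij})$, do the following.

1. *Reject* this bid: remove $j$ from $S_i$ and increase $\tau_{ij}$ by one.
2. Let $X$ be the set of resources that complete $S_i$ to a base. Note that $j\in X$. If some $k\in X$ has $\tau_{ik}<T$, add to $S_i$ one with least tolerance. Otherwise add an element of $X\cap S_i^0$, which exists by augmentation.

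Tolerances never exceed $R$, so there are at most $nmR$ rejections. A user's tolerance and bid at a resource do not change until she is rejected there, and frozen users are never rejected. We prove three invariants.

**(A) Each $S_i$ is a minimum-weight base for the weights $\tau_{i\cdot}$.**

First, Step 2 always adds an element of $X$ with least tolerance. This is clear in its first case. In the second case, the added element $k$ was in $S_i^0$ and has since been rejected in this phase. Hence $\tau_{ik}\le T$, while all elements of $X$ have tolerance at least $T$.

Let $\tau$ be the tolerance at $j$ before the rejection. By minimality of the old base, every element of $X$ has tolerance at least $\tau$. If the added element has tolerance $\tau$, the new base attains the old minimum weight, so it is still a minimum. Otherwise the least tolerance in $X$ is $\tau+1$, the new tolerance of $j$. Then the old base still has no improving exchange, and the new base has the same weight as the old one.

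**(B) Once a bid $t$ has been rejected at $j$, the users of $j$ who are frozen or bid at least $t$ always have total weight greater than $t$.**

Just after the rejection, all remaining users are of this kind, and their total weight exceeds $t$ by the rejection rule. Arrivals and the lowering of $T$ preserve the claim. Consider a later rejection of a bid $t'$ at $j$. If $t'<t$, the departing user was not counted. If $t'\ge t$, all remaining users are counted, and their weight exceeds $t'\ge t$.

**(C) At the start of phase $T$, every user $i$ of every resource $j$ satisfies $r_j(L_j)\le\max(\tau_{ij},T)$. At termination this holds with $T=0$.**

This is trivial for $T=R$. Consider the end of phase $T$. If $j$ has an active user, one with lowest bid is not rejected, so $r_j(L_j)\le T-1$.

Otherwise all users of $j$ are frozen. Every frozen user $i$ has $j\in S_i^0$, since she either was frozen there at the start of the phase or entered through the second case of Step 2. So $L_j$ is at most its value at the start of the phase. Tolerances only increase, so the induction hypothesis gives $r_j(L_j)\le\max(\tau_{ij},T)=\tau_{ij}$. This proves (C).

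Now consider the final bases and a resource $k\in A_i\setminus S_i$. If $\tau_{ik}\ge1$, the bid $\kappa_k(\tau_{ik}-1)-w_{ik}$ was rejected at $k$. By (B),

$$\kappa_k(\tau_{ik}-1)<L_k+w_{ik}\le W_k,$$

so $r_k(L_k+w_{ik})\ge\tau_{ik}$. This inequality is trivial if $\tau_{ik}=0$. Whenever $S_i-j+k$ is a base, (C) and (A) now give

$$r_j(L_j)\le\tau_{ij}\le\tau_{ik}\le r_k(L_k+w_{ik}).\qquad∎$$

*Proof of Theorem 2.* (a) Assume that some cost is positive, since otherwise every profile is an equilibrium. Let $f_{\min}$ and $f_{\max}$ be the least and greatest positive values of the $f_j$ on their domains $\{0,\dots,W_j\}$. They can be found by binary search and have polynomial bit length. Put

$$r_j(L)=\begin{cases}0&\text{if }f_j(L)=0,\\ 1+\lfloor\log_{1+\varepsilon}(f_j(L)/f_{\min})\rfloor&\text{otherwise.}\end{cases}$$

Then $R\le1+\log_{1+\varepsilon}(f_{\max}/f_{\min})$ is polynomial in the input size and $1/\varepsilon$. Inequality (5) implies $f_j(L_j)\le(1+\varepsilon)f_k(L_k+w_{ik})$.

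For a deviation from $S_i$ to a base $S'$, sum this inequality over the pairs $(j,\pi(j))$ of the exchange bijection. The costs of resources in $S_i\cap S'$ do not change. Hence the player's cost is at most $1+\varepsilon$ times her cost after deviating.

(b) Let $r_j(L)$ be the number of list entries smaller than $f_j(L)$. Both loads in (5) are attainable, so (5) implies $f_j(L_j)\le f_k(L_k+w_{ik})$. Sum as in (a). ∎

## 5. Pairwise interference is hard

*Proof of Theorem 3.* An improving move lexicographically decreases the vector of players' costs sorted in nonincreasing order, because every player whose cost rises ends below the mover's old cost. So the problem is in PLS.

For hardness we use a theorem of Scheder and Tantow [ST]. Given a 4-CNF formula $C_1\wedge\dots\wedge C_s$ in which $C_q$ has weight $2^q$, it is PLS-complete to find an assignment whose satisfied weight cannot be increased by flipping one variable. We may assume that no clause is a tautology. A flip is improving exactly when the highest-numbered clause whose value changes becomes true.

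**Levels.** On each resource we specify *conflicts*. A conflict is a set $Q$ of one or two players together with a positive integer *level* $\ell$. Its coefficient is $a_{jQ}=M^\ell$, where $M$ is an integer greater than $\alpha$ times the total number of conflicts. All other coefficients are zero.

The level of a resource is the highest level of a conflict contained in its user set, or $0$ if there is none. By the choice of $M$, in an α-approximate equilibrium no player can move so that her new resource has a lower level than her current one.

**A control circuit.** Take a polynomial-size circuit that selects the first improving flip of an assignment, if there is one. For each literal $z$ it has an output gate $o_z$, which is true exactly when the selected flip changes $z$ from true to false. By De Morgan's laws we may use only AND and OR gates, with one input "$z$ is false" for each literal $z$. For a suitable $D\ge3$, give the gates levels $\lambda_\gamma\in\{2,\dots,D-1\}$ that strictly decrease along wires.

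**The game.** There is one resource for each literal and one for each gate. The resource of literal $z$ also represents the circuit input "$z$ is false". There are four kinds of players.

- *Variable players.* The player of variable $x$ chooses resource $x$ or $\bar x$, and the literal she occupies is regarded as false. On each of the two she forms a singleton conflict of level $D$.
- *Pointers.* For each clause $C_q$ and literal $y\in C_q$, a pointer $(q,y)$ chooses a literal $z\in C_q$. On $z$ she forms a conflict with the variable player of $z$. Its level is $D+2q$ if $z=y$, and $D+2q+1$ otherwise.
- *Drivers.* An AND gate has one driver, who watches all its inputs. An OR gate has one driver for each input, who watches only that input. A driver of $\gamma$ chooses the resource of $\gamma$ or that of a watched input. Her only conflict is a singleton of level $\lambda_\gamma$ on $\gamma$.
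- *Signals.* The signal of literal $z$ chooses $z$ or $o_z$. Her only conflict is a singleton of level $1$ on $z$.

Fix an α-approximate equilibrium. A false literal has level at least $D$. A true literal has level $1$ if its signal is there, and $0$ otherwise. Call a gate *on* if one of its own drivers occupies it. Its level is then $\lambda_\gamma$, and otherwise it is $0$. Call a literal resource *on* if the literal is false.

**The circuit is evaluated correctly.** Consider a driver of $\gamma$. If all the inputs she watches are on, they have levels above $\lambda_\gamma$, so she occupies $\gamma$. If one is off, it offers her a level of at most $1$, so she does not occupy $\gamma$. By induction, the gates that are on are exactly the true gates.

If $o_z$ is off, it has level $0$, so the signal of $z$ stays there. If $o_z$ is on, then $z$ is true and offers level $1$, so the signal occupies $z$.

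**The assignment is locally optimal.** Suppose not, and let the selected flip make $z$ false. Then $z$ has level $1$, and every other true literal has level $0$. Let $C_q$ be the highest-numbered clause whose value changes under the flip. It is currently false and contains $\bar z$.

The resource $\bar z$ has level at least $D+2q$. This is clear if pointer $(q,\bar z)$ is there. Otherwise that pointer is at level at least $D+2q+1$, and she would move to $\bar z$ unless its level were already that high.

Next, no pointer of a clause $C_{q'}$ with $q'\ge q$ occupies $z$. Such a clause contains the true literal $z$, so $q'>q$, and it stays true after the flip. It therefore contains another literal that is currently true. That literal has level $0$, and the pointer would move there.

Consequently, the variable player can move from $\bar z$ to $z$ and reach a level of at most $D+2q-1$. This contradicts equilibrium. ∎

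## 6. Open problems

Two cases with binary weights remain between Theorems 1 and 2. The first is exact computation for arbitrary nonlinear costs, where the floor constraints are no longer built from differences of prices. The second is exact computation for affine costs over general matroids, where a player's demand need not have a small monotone circuit. It would also be interesting to prove Theorem 1 without mean-payoff games.
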